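# A complete classification of stable model categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schwede and Shipley proved that a simplicial, cofibrantly generated, proper, stable model category with a set of compact generators is Quillen equivalent to a category of modules over a spectral category. We classify stable model categories with none of these hypotheses and no assumption on generators. Their Quillen equivalence classes correspond bijectively to equivalence classes of locally small, complete and cocomplete stable ∞-categories. Every stable model category is Quillen equivalent to a proper spectral one, which is a localization of the small modules over a large spectral category. In particular, the Schwede–Shipley theorem holds for every stable model category with compact generators.

## 1. Introduction

### Previous results

The main theorem of Schwede and Shipley [SS1, Theorem 3.3.3] is the statement quoted in the abstract. They also prove the following [SS1, Theorem 3.9.3].

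> **(SS)** A spectral model category with a set $\mathcal G$ of cofibrant and fibrant compact generators is Quillen equivalent to the category of modules over the full spectral subcategory on $\mathcal G$.

To my knowledge, the strongest related results are these.

* Rezk, Schwede and Shipley [RSS] remove "simplicial", keeping "proper" and "cofibrantly generated".
* Dugger [D2] constructs spectral replacements for stable combinatorial, or more generally presentable, model categories. The introduction to the arXiv version describes spectral enrichment in complete generality as "a worthwhile challenge".
* Heider [He] weakens compact generation to well generation, for model categories that are already spectral.
* Lurie proves ∞-categorical versions [HA, 7.1.2.1, 1.4.4.9]. These do not by themselves give Quillen equivalences. The passage back to model categories is known for *presentable* ∞-categories and *combinatorial* model categories, by work of Dugger, Lurie and Pavlov; see [HTT, A.3.7.6] and [P].
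* Schwede and Shipley [SS2] characterize, without technical hypotheses, the stable model categories Quillen equivalent to spectra or to their localizations at subrings of $\mathbb Q$.

### New results

Write $M_\infty$ for the ∞-categorical localization of a model category $M$ at its weak equivalences. Call an ∞-category *bicomplete* if it is locally small and has all small limits and colimits.

**Theorem A (existence).** For every bicomplete stable ∞-category $\mathcal C$ there are proper stable model categories $N(\mathcal C)$ and $N^\Sigma(\mathcal C)$ with underlying ∞-category $\mathcal C$, and a Quillen equivalence between them. The model category $N^\Sigma(\mathcal C)$ is spectral. It is a left Bousfield localization of the category of small modules over a large spectral category.

**Theorem B (comparison).** Let $\mathcal C$ be as above, let $M$ be any stable model category, and let $F\colon\mathcal C\to M_\infty$ be a left adjoint. There are a stable model category $E$ and left Quillen functors
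$$N(\mathcal C)\xrightarrow{\ k\ }E\xleftarrow{\ i\ }M$$
such that $i$ is a Quillen equivalence and $i_\infty^{-1}k_\infty\simeq F$.

**Main Theorem.**

1. The assignment $M\mapsto M_\infty$ is a bijection from Quillen equivalence classes of stable model categories to equivalence classes of bicomplete stable ∞-categories. Every equivalence $M_\infty\simeq M'_\infty$ is induced by a zigzag of four Quillen equivalences.
2. Every stable model category is Quillen equivalent to a proper spectral model category.
3. Every stable model category with a set $\mathcal G$ of compact generators is Quillen equivalent to the category of modules over a spectral category with object set $\mathcal G$. For a single generator, this is a symmetric ring spectrum.

Part 3 removes all three technical hypotheses from the Schwede–Shipley theorem. Part 2 gives spectral, and hence simplicial, replacement in complete generality. Part 1 extends the stable Dugger–Lurie correspondence beyond presentability. It applies, for example, to chain complexes of abelian groups with the chain homotopy equivalences, which have no set of generators at all [SS1, 2.4(iii)].

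### Method

Mapping a presheaf category to $M$ by means of resolutions is Dugger's idea [D1]. Without generators, the indexing category must be large, and two problems arise.

The first is that small presheaves on a large category need not have limits. We construct a large *inverse* category over $\mathcal C$ on which they do (§2). The second is that the resulting functor to $M$ need not have a right adjoint. We put a model structure on its comma category, for which the right adjoint is needed only up to homotopy on fibrant objects (§6). These two constructions are the new ingredients.

We also use small-presheaf techniques of Freyd, Day–Lack [DL] and Chorny–Dwyer [CD]. The localization is in the style of Bousfield–Friedlander [BF] and Biedermann–Chorny [BC], and the stable frames are those of [SS2].

### Conventions

Fix an uncountable strongly inaccessible cardinal $\kappa$. *Small* means of cardinality less than $\kappa$. The model categories and ∞-categories in the theorems have at most $\kappa$ equivalence classes of objects. This is the usual convention that objects form a class. Auxiliary constructions take place in a larger universe.

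Model categories are closed model categories in Quillen's sense, locally small and with all small limits and colimits. Stable model categories are pointed. **Factorizations are not required to be functorial**, and we do not claim that those we construct are. Quillen equivalence classes are defined by zigzags.

We use the following standard facts.

**(F1)** For every model category $M$, the ∞-category $M_\infty$ is bicomplete, has homotopy category $\mathrm{Ho}(M)$, and is also the localization of the subcategory of cofibrant objects. Homotopy limits and colimits compute limits and colimits in $M_\infty$. This applies in particular to limits of Reedy fibrant diagrams on small inverse categories. Quillen adjunctions induce adjunctions, which are equivalences exactly for Quillen equivalences [C, Chapter 7], [MG]. Consequently a pointed $M$ is stable if and only if $M_\infty$ is.

**(F2)** A *frame* is a Reedy cofibrant cosimplicial object whose structure maps are weak equivalences. If $A^\bullet$ is a frame and $Y$ is fibrant, the canonical map $\operatorname{colim}_n M(A^n,Y)\to\mathrm{Map}_{M_\infty}(A^0,Y)$ is an equivalence [DK]. The colimit is taken in spaces, and may be taken over face maps only.

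**(F3)** For an ∞-category $\mathcal B$, the covariant model structure on simplicial sets over $\mathcal B$ presents the ∞-category of functors from $\mathcal B$ to spaces. Its cofibrations are the monomorphisms, its fibrant objects are the left fibrations, and left anodyne maps are weak equivalences. A vertex $x$ corresponds to $\mathrm{Map}(x,-)$. Composition with $\mathcal B\to\mathcal B'$ corresponds to left Kan extension [HTT, §§2.1.4, 2.2.1].

**(F4)** Let $\mathrm{Sp}$ and $\mathrm{Sp}^\Sigma$ be sequential and symmetric spectra of simplicial sets. Their stable model structures are proper and simplicial. They have generating sets $I$ of cofibrations and $J$ of trivial cofibrations with finitely presentable domains. The cofibers of the maps in $I$ are spheres. The forgetful functor $\mathrm{Sp}^\Sigma\to\mathrm{Sp}$ is a right Quillen equivalence [BF], [SS2, §4], [HSS]. We write $\mathcal Sp$ for the common underlying ∞-category and $\mathbb S$ for the sphere spectrum.

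We write $\mathrm{Map}$ for mapping spaces and $\mathrm{map}$ for mapping spectra. From now on $\mathcal C$ is a bicomplete stable ∞-category.

## 2. An inverse category over $\mathcal C$

**Proposition 2.1.** There are an ordinary category $D$, a degree function $d\colon\operatorname{ob}D\to\kappa$ and a functor $\gamma\colon D\to\mathcal C$ with the following properties.

* **(D1)** Nonidentity morphisms strictly lower degree. For each $\alpha<\kappa$, the full subcategory $D_\alpha$ of objects of degree $<\alpha$ is small.
* **(D2)** For each $\beta<\kappa$, every small diagram in $D$ has a cone whose vertex $w$ has degree $\ge\beta$, and through which every cone with vertex of degree $>d(w)$ factors.
* **(D3)** For each $\beta<\kappa$ there are a functor $T\colon D\to D$ with values in degrees $\geq\beta$ and a natural transformation $T\to\mathrm{id}$ inverted by $\gamma$.
* **(D4)** For each $y\in\mathcal C$ there are a semisimplicial object $y_\bullet$ of $D$ and an equivalence $\gamma y_\bullet\simeq\mathrm{const}\,y$ such that the induced map of spaces
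$$\operatorname{colim}_n D(c,y_n)\to\mathrm{Map}(\gamma c,y)$$
is an equivalence for all $c$ of sufficiently large degree.

*Proof.* Replace $\mathcal C$ by a minimal quasicategory. Then every small set of vertices spans a small simplicial set [HTT, 5.4.1.2]. List the vertices as $(x_\xi)_{\xi<\kappa}$, allowing repetitions. Let $\mathcal C_\alpha$ be the full subcategory on the $x_\xi$ with $\omega\cdot\xi\le\alpha$. Note that $\mathcal C_{\alpha+1}=\mathcal C_\alpha$. Put $\lambda_\alpha=\max(\aleph_0,|\alpha|,|\mathcal C_\alpha|)$.

The $\omega$-step small object argument for left horns factors any map $B\to\mathcal C_\alpha$ as a left anodyne map followed by a left fibration:
$$B\to T_\alpha B\to\mathcal C_\alpha .$$
This is natural in $B$ and for the inclusions $\mathcal C_\alpha\subseteq\mathcal C_{\alpha'}$. If $|B|\le\lambda_\alpha$, then $|T_\alpha B|\le\lambda_\alpha$.

The objects $c$ of $D$ of degree $\alpha$ are representatives of the isomorphism classes of left fibrations $K_c\to\mathcal C_\alpha$ such that $|K_c|\le\lambda_\alpha$ and $K_c$ has an initial object. If $d(c)>d(c')$, a morphism $c\to c'$ is a simplicial map $K_{c'}\to K_c$ over $\mathcal C$. The only other morphisms are identities. This gives (D1).

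A vertex of a quasicategory is initial exactly when its inclusion is left anodyne. So by (F3), $c\mapsto K_c$ defines a functor from $D^{op}$ to corepresentable functors on $\mathcal C$. By Yoneda's lemma this is a functor $\gamma\colon D\to\mathcal C$.

*(D2).* Given a small diagram $(c_s)$, let $B=\operatorname{colim}_sK_{c_s}$, formed in simplicial sets over $\mathcal C$. Choose a limit cone $B^\triangleleft\to\mathcal C$. Choose $\delta\ge\beta$, larger than every $d(c_s)$, such that this cone lies in $\mathcal C_\delta$ and $|B^\triangleleft|\le\lambda_\delta$. The inclusion of the cone point in $B^\triangleleft$ is left anodyne. Hence $T_\delta(B^\triangleleft)$ defines an object $w$ of degree $\delta$, with a cone over the diagram.

A cone with vertex $c$ of degree $\alpha>\delta$ is a map $B\to K_c$ over $\mathcal C$. The induced map
$$(K_c)_{/B}\to(\mathcal C_\alpha)_{/B}$$
is a left fibration, because $\Lambda^n_r\star B\subset\Delta^n\star B$ is left anodyne for $r<n$. Its source is nonempty, because $K_c$ has an initial object. The chosen limit cone is a terminal object of its target. Lifting an arrow to this terminal object gives an extension $B^\triangleleft\to K_c$ over $\mathcal C$. Since $K_c\to\mathcal C_\alpha$ is a left fibration, this extends further to $T_\delta(B^\triangleleft)$. That extension is the required morphism $c\to w$.

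*(D3).* The function $t(\alpha)=\beta+\alpha+1$ is strictly increasing, and $t(\alpha)>\alpha$. For $c$ of degree $\alpha$, let $Tc$ be the object of degree $t(\alpha)$ given by $T_{t(\alpha)}K_c$. Naturality of the factorization makes $T$ a functor. The left anodyne maps $K_c\to T_{t(\alpha)}K_c$ give the transformation $T\to\mathrm{id}$.

*(D4).* Choose $\beta$ with $y\in\mathcal C_\beta$, and put $K=T_\beta\{y\}$. Let $\Gamma^n$ be the nerve of the contractible groupoid on $\{0,\dots,n\}$. Then
$$K\times\Gamma^n\to\mathcal C_\beta=\mathcal C_{\beta+n}$$
is a left fibration whose source has an initial object. It defines an object $y_n$ of degree $\beta+n$. The cofaces of $\Gamma^\bullet$ make $y_\bullet$ a semisimplicial object. The covariant equivalences $K\times\Gamma^n\to K\leftarrow\{y\}$ identify $\gamma y_\bullet$ with the constant diagram.

Suppose $d(c)=\alpha\ge\beta+\omega$. In the covariant model structure over $\mathcal C_\alpha$, the cosimplicial object $K\times\Gamma^\bullet$ is a frame and $K_c$ is fibrant. By (F2), $\operatorname{colim}_nD(c,y_n)$ is the derived mapping space from $K$ to $K_c$ over $\mathcal C_\alpha$. Left Kan extension along the full inclusion $\mathcal C_\alpha\subseteq\mathcal C$ is fully faithful. So this is also the derived mapping space over $\mathcal C$, namely $\mathrm{Map}(\gamma c,y)$. These identifications are induced by the functors that define $\gamma$. ∎

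Fix such a pair $(D,\gamma)$.

## 3. Small presheaves

A presheaf on $D$ with values in a locally small cocomplete category is *small* if it is the left Kan extension of its restriction to some $D_\alpha$. The same then holds for all larger $\alpha$. Small presheaves form a locally small category, closed under small objectwise colimits.

Write $h_c=D(-,c)$. A presheaf of sets is *free* if it is a small coproduct of representables, and *petty* if it is a quotient of a free presheaf. It is small exactly when it is a coequalizer of free presheaves. Let $U_\beta$ be the presheaf that is a point in degrees $\ge\beta$ and empty elsewhere.

**Lemma 3.1.** Small presheaves of sets on $D$ are closed under small objectwise limits. Each $U_\beta$ is small.

*Proof.* Given (D1) and (D2), this is a standard argument; compare [DL].

A small limit of representables is generated by the cone in (D2) together with the small set of cones with vertex of degree $\le d(w)$. So it is petty. A small limit of free presheaves is a small coproduct of limits of representables, so it too is petty.

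It follows that $X$ is small if and only if it has a free cover $P\to X$ with petty kernel pair. Sufficiency is clear. Conversely, suppose $X$ is the coequalizer of free presheaves $P'\rightrightarrows P$. The kernel pair of $P\to X$ is the equivalence relation generated by $P'$, which is a countable union of images of finite limits of free presheaves.

A small limit $X$ of free presheaves is therefore small, since the kernel pair of a free cover of $X$ is again a limit of free presheaves.

For products, write each $X_s$ as the coequalizer of $R_s\rightrightarrows P_s$, where $P_s$ is free and $R_s$ is a free cover of the kernel pair. Then $\prod X_s$ is the coequalizer of $\prod R_s\rightrightarrows\prod P_s$, so it is small.

Let $Z$ be the equalizer of two maps $X\rightrightarrows Y$ of small presheaves. Choose free covers $P\to X$, $Q\to Y$ and $R\to Q\times_YQ$, and lift the two maps to $P\rightrightarrows Q$. Then $Z$ is a quotient of $P\times_{Q\times Q}R$, so it is petty. The kernel pair of a free cover $P'\to Z$ is an equalizer of maps $P'\times P'\rightrightarrows X$. It is petty by what was just proved, so $Z$ is small.

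Finally, $U_\beta$ is petty by (D1) and (D2) for the empty diagram. A free cover $P\to U_\beta$ has kernel pair $P\times P$, which is petty. ∎

Let $\mathcal V$ be $\mathrm{Sp}$ or $\mathrm{Sp}^\Sigma$, and let $N_{\mathcal V}$ be the category of small presheaves $D^{op}\to\mathcal V$. For $\mathcal V=\mathrm{Sp}^\Sigma$, these are the small modules over the spectral category $\Sigma^\infty_+D$.

For a $\mathcal V$-valued presheaf $X$, let $X_{n,m}$ be the presheaf of $m$-simplices in level $n$. Limits and connected colimits are computed on these components. Since the terminal presheaf of sets is small, all categories $c\downarrow D_\alpha$ are connected once $\alpha$ is large. Hence $X$ is small if and only if its countably many components are small.

By Lemma 3.1, $N_{\mathcal V}$ is closed under small limits. For $A\in\mathcal V$ and $X\in N_{\mathcal V}$, the presheaf $\mathcal V(A,X(-))$ is an equalizer of products of components, so it is small. Thus $N_{\mathcal V}$ is also closed under objectwise tensors and cotensors with pointed simplicial sets, and with symmetric spectra when $\mathcal V=\mathrm{Sp}^\Sigma$.

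Any presheaf $X\colon D^{op}\to\mathcal V$, small or not, determines an object $uX$ of $\mathrm{Fun}(D^{op},\mathcal Sp)$. Put $jc=\Sigma^\infty_+h_c$. Let $\mathcal P_\alpha\subseteq\mathrm{Fun}(D^{op},\mathcal Sp)$ be the smallest stable subcategory closed under small colimits and containing $jc$ for all $c\in D_\alpha$. Put
$$\mathcal P=\bigcup_{\alpha<\kappa}\mathcal P_\alpha .$$
Since $\kappa$ is regular, $\mathcal P$ is closed under small colimits.

**Proposition 3.2.**

(a) The objectwise weak equivalences and fibrations define a proper simplicial model structure on $N_{\mathcal V}$, called *projective*. Its cofibrations lift against all objectwise trivial fibrations of presheaves, small or not. Its trivial cofibrations lift against all objectwise fibrations.

(b) For this model structure, $u$ induces an equivalence $(N_{\mathcal V})_\infty\simeq\mathcal P$.

(c) Let $X$ be small and let $P$ be any presheaf with $uP\in\mathcal P$. Every map $X\to P$ factors as $X\to X'\to P$, with $X'$ small and $X'\to P$ an objectwise weak equivalence.

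*Proof.* (a) We use the small object argument as in [CD]. Let $X\to Y$ be a map in $N_{\mathcal V}$. For each $A\to B$ in $I$, the presheaf of lifting problems
$$c\mapsto\mathcal V(A,X(c))\times_{\mathcal V(A,Y(c))}\mathcal V(B,Y(c))$$
is small, so it is generated by a small set of elements. For each generator, lying over $c$ say, attach a cell $h_c\cdot A\to h_c\cdot B$ to $X$. The dot denotes the copower. The resulting small presheaf contains a solution of every original lifting problem, at every object of $D$.

After $\omega$ repetitions, we have factored the map as a relative cell complex followed by an objectwise trivial fibration. The same construction with $J$ gives the other factorization. These relative cell complexes are objectwise cofibrations, respectively objectwise trivial cofibrations, and they have the stated lifting properties. The retract argument gives the model axioms. Properness and the cotensor form of the simplicial axiom hold objectwise.

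(b) The induced functor is conservative and preserves finite limits and small colimits, since these are computed objectwise. In particular its source is stable. Let $\mathbb S^n$ be a cofibrant $n$-sphere, $n\in\mathbb Z$. By adjunction and Yoneda's lemma, $u$ induces the bijection
$$[h_c\cdot\mathbb S^n,Y]\cong\pi_nY(c)\cong[\Sigma^njc,uY].$$
By (a), every object is built from the $h_c\cdot\mathbb S^n$ by small homotopy colimits. So $u$ is fully faithful with image in $\mathcal P$. Its essential image is stable, is closed under small colimits and contains each $jc$. It therefore equals $\mathcal P$.

(c) Choose a cell complex $X^c$ with a weak equivalence $X^c\to X$. Choose $\alpha$ with $uX^c,uP\in\mathcal P_\alpha$. Factor $X^c\to P$ as $X^c\to Z\to P$ by the ordinary small object argument for the maps $h_c\cdot I$ with $c\in D_\alpha$. Then $Z$ is small. The cofiber of $uZ\to uP$ lies in $\mathcal P_\alpha$ and vanishes on $D_\alpha$, so it is zero. Put $X'=X\sqcup_{X^c}Z$. By left properness, $Z\to X'$ is a weak equivalence, and hence so is $X'\to P$. ∎

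## 4. Proof of Theorem A

Define $\rho\colon\mathcal C\to\mathrm{Fun}(D^{op},\mathcal Sp)$ by $\rho y=\mathrm{map}(\gamma-,y)$.

**Proposition 4.1.** The functor $\rho$ is fully faithful and takes values in $\mathcal P$. It has a left adjoint $\Lambda\colon\mathcal P\to\mathcal C$.

*Proof.* Call $Z\in\mathrm{Fun}(D^{op},\mathcal Sp)$ *bounded* if, for some $\beta$, it vanishes in degrees $\ge\beta$.

*Claim 1: a bounded $Z$ lies in $\mathcal P$.* Let $Z'\in\mathcal P_\beta$ be the ∞-categorical left Kan extension of $Z|_{D_\beta}$. The functor $(U_\beta)_+\wedge-$ preserves $\mathcal P$. Indeed, it preserves colimits and sends $jc$ to $u((U_\beta\times h_c)\cdot\mathbb S)$, which lies in $\mathcal P$ by Lemma 3.1 and Proposition 3.2(b). Since $(U_\beta)_+\wedge Z=0$, the counit $Z'\to Z$ induces a map
$$\operatorname{cofib}\big((U_\beta)_+\wedge Z'\to Z'\big)\to Z .$$
This is an equivalence in degrees $<\beta$, and both sides vanish elsewhere.

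*Claim 2: $\mathrm{map}(Z,\rho z)=0$ for bounded $Z$ and all $z\in\mathcal C$.* Take $T$ as in (D3). Precomposition with $T$ gives a functor $T^*$ and a natural transformation $\mathrm{id}\to T^*$, which is an equivalence on $\rho z$. By naturality, every composite $\Sigma^nZ\to\rho z\simeq T^*\rho z$ factors through $T^*\Sigma^nZ=0$.

Now let $Y_y=\mathrm{Map}(\gamma-,y)$ and $H=\operatorname{colim}_nh_{y_n}$, as presheaves of spaces. By (D4), there is a map $H\to Y_y$ such that $\Sigma^\infty_+H\to\Sigma^\infty_+Y_y$ has bounded cofiber.

Claim 1 gives $\Sigma^\infty_+Y_y\in\mathcal P$. Since $Y_0$ is terminal, the reduced suspension spectrum $\Sigma^\infty Y_y$ also lies in $\mathcal P$. Hence so does
$$\rho y\simeq\operatorname{colim}_n\Sigma^{-n}\Sigma^\infty Y_{\Sigma^ny}.$$

Claim 2 shows that the second map in
$$\mathrm{Map}(y,z)\to\mathrm{Map}(Y_y,Y_z)\to\mathrm{Map}(H,Y_z)\simeq\lim_n\mathrm{Map}(\gamma y_n,z)$$
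is an equivalence. The composite is an equivalence, because $\gamma y_\bullet$ is constant on a weakly contractible category. So $y\mapsto Y_y$ is fully faithful. It preserves finite limits, and the induced fully faithful functor on spectrum objects is $\rho$.

Finally, consider those $X\in\mathcal P$ for which $\mathrm{map}(X,\rho-)$ is corepresentable. They include each $jc$, and they are closed under shifts and small colimits. So $\Lambda$ exists. ∎

We use the following elementary criterion twice.

**Lemma 4.2.** Suppose a complete and cocomplete category has a weak factorization system $(\mathrm{Cof},\mathrm{Triv})$. Let $W\supseteq\mathrm{Triv}$ be closed under retracts and satisfy two-out-of-three. Suppose there is a class $S$ of maps such that:

(i) maps in $S$ have the right lifting property against $\mathrm{Cof}\cap W$;

(ii) every map factors as a map in $W$ followed by a map in $S$.

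Then $\mathrm{Cof}$ and $W$ define a model structure with trivial fibrations $\mathrm{Triv}$. Its fibrations are the retracts of composites $sq$ with $s\in S$ and $q\in\mathrm{Triv}$.

*Proof.* Define fibrations by lifting against $\mathrm{Cof}\cap W$. Write any map as $sw$ by (ii), and write $w=qa$ with $a\in\mathrm{Cof}$ and $q\in\mathrm{Triv}$. Then $a\in W$ and $sq$ is a fibration. This gives the second factorization, and the retract argument gives the description of the fibrations. A fibration in $W$ factors as $qa$ with $a\in\mathrm{Cof}\cap W$ and $q\in\mathrm{Triv}$, so it is a retract of $q$. ∎

Call a presheaf $X$ *local* if $uX$ lies in the essential image of $\rho$. Apply Lemma 4.2 to $N_{\mathcal V}$ with the projective cofibrations. Let $W$ consist of the maps inverted by $\Lambda u$, and let $S$ consist of the objectwise fibrations with local fiber.

*Condition (i).* Let $a\colon A\to B$ be a cofibration in $W$, and let $p\colon X\to Y$ lie in $S$. The projective structure is proper. By [Hi, 13.2.1], it therefore suffices to prove lifting after replacing $a$ by a weakly equivalent cofibration of cofibrant objects, and $p$ by a weakly equivalent fibration of fibrant objects. The map of simplicial mapping spaces
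$$\mathrm{Map}(B,X)\to\mathrm{Map}(A,X)\times_{\mathrm{Map}(A,Y)}\mathrm{Map}(B,Y)$$
is then a Kan fibration. The corresponding square of mapping spectra in $\mathcal P$ has total fiber $\mathrm{map}(\operatorname{cofib}a,\operatorname{fib}p)$. This vanishes, since $\Lambda\operatorname{cofib}a=0$ and $\operatorname{fib}p$ is local. So the Kan fibration is trivial, and hence surjective on vertices.

*Condition (ii).* It suffices to factor an objectwise fibration $f\colon X\to Y$. Let $K$ be a cofibrant replacement of its fiber. Choose a cofibration $K\to K'$ representing the unit $uK\to\rho\Lambda uK$. Put $Z=X\sqcup_KK'$, and map $Z$ to $Y$ by $f$ and zero. By left properness this is a homotopy pushout, so $X\to Z$ lies in $W$. By stability, $K\to X\to Y$ is a homotopy cofiber sequence. Hence so is $K'\to Z\to Y$, and the homotopy fiber of $Z\to Y$ is local. Now factor $Z\to Y$ as an objectwise weak equivalence followed by an objectwise fibration.

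Denote the resulting model categories by $N(\mathcal C)$ for $\mathcal V=\mathrm{Sp}$ and by $N^\Sigma(\mathcal C)$ for $\mathcal V=\mathrm{Sp}^\Sigma$. By Propositions 3.2(b) and 4.1, $\Lambda u$ identifies the underlying ∞-category of each with $\mathcal C$. So both are stable. Both are proper, because $u$ sends pushouts along cofibrations and pullbacks along fibrations to bicartesian squares, and $\Lambda$ is exact.

The Quillen equivalence of (F4), applied objectwise, preserves small presheaves in both directions. Its right adjoint preserves $\mathrm{Triv}$ and $S$, so it is right Quillen for the localized structures. The derived functor is the identity of $\mathcal C$, so this is a Quillen equivalence.

It remains to show that $N^\Sigma(\mathcal C)$ is spectral. Tensors and cotensors are objectwise. The mapping spectrum from $X$ to $Y$ is the end over any $D_\alpha$ from which $X$ is extended. The projective structure satisfies the spectral axiom, since its cotensor form holds objectwise.

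The only further case is the pushout product of a cofibration $K\to K'$ of symmetric spectra with a cofibration $A\to B$ in $W$. It is a cofibration with cofiber $(K'/K)\wedge(B/A)$. The derived functor $\Lambda u(-\wedge B/A)$ is exact, preserves coproducts and vanishes on $\mathbb S$. So it vanishes identically, and the pushout product lies in $W$. This proves Theorem A. ∎

## 5. Rectification

**Lemma 5.1.** Let $M$ be a stable model category and $\delta\colon D\to M_\infty$ a functor. There is a functor $c\mapsto\Phi_c$ from $D$ to the category of left Quillen functors $\mathrm{Sp}\to M$ such that the diagram $c\mapsto\Phi_c(\mathbb S)$ represents $\delta$.

*Proof.* By (D1), $D$ is inverse with small matching categories. The usual induction on degree gives a Reedy model structure on $M^D$ [Ho, 5.1.3]. Its weak equivalences and cofibrations are objectwise, and its fibrations are in particular objectwise fibrations. The category $M^D$ need not be locally small, but this plays no role below. Let $q\colon M\to M_\infty$ be the localization.

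*Step 1: a strict diagram.* We construct a cofibrant and fibrant $A\in M^D$ and an equivalence $\eta\colon\delta\to qA$. We do so on $D_\alpha$ by induction on $\alpha$, taking unions at limit ordinals.

For $c$ of degree $\alpha$, put $\partial c=c\downarrow D_\alpha$. The nerve of $D_{\alpha+1}$ is obtained from that of $D_\alpha$ by attaching a cone $(\partial c)^\triangleleft$ along $\partial c$ for each such $c$. The diagram $A|_{\partial c}$ is Reedy fibrant. So its limit $M_c$ is fibrant and, by (F1), is a limit in $M_\infty$.

The restriction
$$\mathrm{Fun}((\partial c)^\triangleleft,M_\infty)\to\mathrm{Fun}(\partial c,M_\infty)$$
is an isofibration. Thus $\eta|_{\partial c}$ lifts to an equivalence from the cone given by $\delta$ to a cone $\theta$ on $qA|_{\partial c}$. This cone is classified by a map $\delta c\to qM_c$. Represent that map by a fibration $A(c)\to M_c$ with cofibrant source. The resulting strict cone is equivalent to $\theta$ within the fiber of the restriction. Composing the two equivalences over $\eta|_{\partial c}$ extends $\eta$ to $c$.

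*Step 2: stable frames.* This is the construction of [SS2, §6], performed in $M^D$. A cosimplicial object $B^\bullet$ gives a colimit-preserving functor $B^\bullet\wedge-$ on pointed simplicial sets, with $B^\bullet\wedge\Delta^n_+=B^n$. If $B^\bullet$ is a frame, this functor is objectwise left Quillen [Ho, §5.7]. In that case $\Sigma B^\bullet=B^\bullet\wedge(S^1\wedge\Delta^\bullet_+)$ is a frame on a suspension of $B^0$.

Put $A_0=A$, and let $A_{n+1}$ be a cofibrant and fibrant model for $\Omega A_n$. The counit $\Sigma\Omega A_n\to A_n$ is an isomorphism in $\mathrm{Ho}(M^D)$, since it is so objectwise. Choose frames $A_n^\bullet$ with Reedy trivial fibrations $A_n^\bullet\to\mathrm{const}\,A_n$ that are the identity in degree zero.

Choose a weak equivalence $(\Sigma A_{n+1}^\bullet)^0\to A_n$. It determines a map $\Sigma A_{n+1}^\bullet\to\mathrm{const}\,A_n$, which lifts to a degreewise weak equivalence $\Sigma A_{n+1}^\bullet\to A_n^\bullet$. These maps make the pointed simplicial sets
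$$R_c(Y)_n=M(A_n^\bullet(c),Y)$$
into a spectrum, naturally in $c\in D^{op}$ and $Y\in M$.

The functor $R_c$ has a left adjoint $\Phi_c$, given by the usual coequalizer, with $\Phi_c(\mathbb S)=A(c)$. It sends fibrations to level fibrations, trivial fibrations to level trivial fibrations, and fibrant objects to $\Omega$-spectra. By [SS2, Lemma 4.2], a right adjoint with these properties is right Quillen. ∎

## 6. Proof of Theorem B

Let $G$ be right adjoint to $F\colon\mathcal C\to M_\infty$. Apply Lemma 5.1 to $\delta=F\gamma$. Write $N$ for $N_{\mathrm{Sp}}$ with its *projective* model structure.

For $Y\in M$, let $RY$ be the presheaf $c\mapsto R_c(Y)$. We do not claim that it is small. For $X\in N$, extended from $D_\alpha$, put
$$LX=\int^{c\in D_\alpha}\Phi_c(X(c)).$$
There is a natural bijection $M(LX,Y)\cong\mathrm{Nat}(X,RY)$. So $L\colon N\to M$ is a well-defined functor preserving small colimits. By Proposition 3.2(a), it preserves cofibrations and projective trivial cofibrations.

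**Lemma 6.1.** The left derived functor $\Theta\colon\mathcal P\to M_\infty$ of $L$ is equivalent to $F\Lambda$. If $Y\in M$ is fibrant, then $uRY\simeq\rho GY$. In particular, $RY$ is then local and $uRY\in\mathcal P$.

*Proof.* On cofibrant objects, $L$ preserves weak equivalences, coproducts and pushouts along cofibrations. So $\Theta$ exists and preserves small colimits. Since $L(h_c\cdot\mathbb S)=\Phi_c(\mathbb S)$, we have $\Theta j\simeq F\gamma$. Consider the natural map
$$X\simeq\mathrm{map}(j-,X)\to\mathrm{map}(F\gamma-,\Theta X)\simeq\rho G\Theta X .$$
It induces a map $\mathrm{map}(\Theta X,Y)\to\mathrm{map}(X,\rho GY)$. This is an equivalence for $X=jc$, and therefore for all $X\in\mathcal P$. So $\Theta$ is left adjoint to $\rho G$, and $\Theta\simeq F\Lambda$.

Let $Y$ be fibrant. Choose a cofibrant and fibrant $X\in N$ representing $\rho GY$, and a map $LX\to Y$ representing the counit. On $\pi_n$ at $c$, its adjoint $X\to RY$ induces
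$$[h_c\cdot\mathbb S^n,X]\to[L(h_c\cdot\mathbb S^n),Y].$$
This is the adjunction bijection for $\Theta$. So $X\to RY$ is an objectwise weak equivalence. ∎

Let $E$ be the comma category $L\downarrow M$. Its objects are pairs $(X,Y)$ with $X\in N$ and $Y\in M$, together with a map $LX\to Y$, or equivalently a map $X\to RY$. It is pointed and locally small. Small limits and colimits exist and are computed componentwise.

For a morphism $(f,g)\colon(X,Y)\to(X',Y')$, say that it is:

* in $W$ if $g$ is a weak equivalence;
* in $\mathrm{Cof}$ if $f$ and $LX'\sqcup_{LX}Y\to Y'$ are cofibrations;
* in $\mathrm{Triv}$ if $f$ and $g$ are trivial fibrations;
* in $S$ if $f$ is an objectwise fibration, $g$ is a fibration, and $X\to X'\times_{RY'}RY$ is an objectwise weak equivalence.

**Proposition 6.2.** These classes satisfy the hypotheses of Lemma 4.2.

*Proof.* The pair $(\mathrm{Cof},\mathrm{Triv})$ is a weak factorization system. To factor or lift, do so first in $N$, and then in $M$ relative to the pushout. The conditions on $W$ are clear.

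*Condition (ii).* Given $(X,Y)\to(X',Y')$, factor $Y\to Y'$ as a weak equivalence $Y\to Y''$ followed by a fibration $Y''\to Y'$. The fiber $K$ of this fibration is fibrant. Put $P=X'\times_{RY'}RY''$. Then $P\to X'$ is an objectwise fibration with fiber $RK$. Since $\mathrm{Sp}$ is right proper, we obtain a fiber sequence
$$uRK\to uP\to uX'.$$
The outer terms lie in $\mathcal P$, by Lemma 6.1 and Proposition 3.2(b). Hence $uP\in\mathcal P$. No information about $RY'$ or $RY''$ separately is needed.

By Proposition 3.2(c), the map $X\to P$ factors through an objectwise weak equivalence $X_1\to P$ with $X_1$ small. Factor $X_1\to X'$ in $N$ as a trivial cofibration $X_1\to X''$ followed by a fibration. By Proposition 3.2(a), $X_1\to P$ extends to a map $X''\to P$ over $X'$, which is again an objectwise weak equivalence. Then
$$(X,Y)\to(X'',Y'')\to(X',Y')$$
is the required factorization.

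*Condition (i).* Consider a lifting problem from a map $(A,B)\to(A',B')$ in $\mathrm{Cof}\cap W$ to a map $(X,Y)\to(X',Y')$ in $S$. Put $Q=LA'\sqcup_{LA}B$. The composite $B\to Q\to B'$ is a trivial cofibration, so the lifting problem in $M$ has a solution $\ell\colon B'\to Y$.

Put $P=X'\times_{RY'}RY$. The maps $A'\to X'$ and $A'\to RB'\to RY$ give a map $s\colon A'\to P$ under $A$ and over $X'$.

The map $e\colon X\to P$ is an objectwise weak equivalence between objectwise fibrations over $X'$. Form its mapping path object over $X'$:
$$\widetilde X=X\times_P\big(P^{\Delta^1}\times_{(X')^{\Delta^1}}X'\big).$$
Evaluation at the free endpoint is an objectwise trivial fibration $\widetilde X\to P$. Map $A$ to $\widetilde X$ using constant paths. By Proposition 3.2(a), $s$ lifts to $\widetilde X$ under $A$. We obtain a map $t\colon A'\to X$ under $A$ and over $X'$, and a homotopy from $et$ to $s$ over $X'$. The homotopy is defined on the relative cylinder
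$$Z=(A'\wedge\Delta^1_+)\sqcup_{A\wedge\Delta^1_+}A .$$

The map $A'\sqcup_AA'\to Z$ is a cofibration, and both end inclusions $A'\to Z$ are projective trivial cofibrations. The functor $L$ preserves these properties. Therefore $LZ\sqcup_{LA}B$ is a cylinder for $Q$ in the model category of objects of $M$ under $B$ and over $Y'$.

Let $m\colon Q\to Y$ be given by $LA'\xrightarrow{Lt}LX\to Y$ and by $B\to Y$. The adjoint of $Z\to P\to RY$ gives a left homotopy from $m$ to $\ell|_Q$, under $B$ and over $Y'$. In that model category $Q$ is cofibrant, $Y$ is fibrant and $Q\to B'$ is a cofibration. By the homotopy extension property, $m$ extends to a map $\ell'\colon B'\to Y$ under $B$ and over $Y'$. Since $\ell'|_Q=m$, the pair $(t,\ell')$ is a morphism of $E$. It solves the lifting problem. ∎

So $E$ is a model category. Define
$$i(Y)=(0,Y),\qquad k(X)=(X,LX).$$
Their right adjoints are the projections $(X,Y)\mapsto Y$ and $(X,Y)\mapsto X$.

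The functor $i$ preserves cofibrations and weak equivalences. A map $i(B)\to(X,Y)$ is a weak equivalence exactly when its adjoint $B\to Y$ is. So $i$ is a Quillen equivalence, whose inverse is induced by the projection to $M$. In particular $E$ is stable.

The right adjoint of $k$ preserves trivial fibrations. It sends a map $(f,g)\in S$ to the objectwise fibration $f$. The fiber of $f$ is objectwise equivalent to $R(\operatorname{fib}g)$, which is local by Lemma 6.1. So $f$ is a fibration of $N(\mathcal C)$. By the description of fibrations in Lemma 4.2, $k\colon N(\mathcal C)\to E$ is left Quillen.

Finally, the composite of $k$ with the projection to $M$ is $L$. By Lemma 6.1, $i_\infty^{-1}k_\infty\simeq F$. This proves Theorem B. ∎

## 7. Proof of the Main Theorem

1. The assignment is well defined by (F1) and surjective by Theorem A. Given an equivalence $F\colon M_\infty\to M'_\infty$, put $\mathcal C=M_\infty$. Apply Theorem B to the identity and to $F$. This gives left Quillen functors
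$$M\to E\leftarrow N(\mathcal C)\to E'\leftarrow M'.$$
Each induces an equivalence of ∞-categories, so each is a Quillen equivalence. The zigzag induces $F$.

2. With $\mathcal C=M_\infty$, Theorems A and B give Quillen equivalences
$$M\to E\leftarrow N(\mathcal C)\to N^\Sigma(\mathcal C).$$

3. Transport $\mathcal G$ along the zigzag in part 2, and choose cofibrant and fibrant representatives in $N^\Sigma(\mathcal C)$. They are compact generators, because Quillen equivalences induce triangulated equivalences. Since $N^\Sigma(\mathcal C)$ is spectral, (SS) applies. ∎

Stability is used in the factorization arguments of §§4 and 6. We make no claim about the analogous classification of unstable model categories.
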